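\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title[]{On the equational theory of soluble groups of small derived length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Relatively free groups of derived length at most $3$ are shown to be
residually finite and, in finite rank, to satisfy the maximum condition
for fully invariant subgroups. Hence implication between identities is
decidable for groups of derived length at most $3$. The bound is sharp:
all three statements fail for derived length $4$.
\end{abstract}

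\maketitle

\section{Introduction}

By Philip Hall's theorems \cite{hall1,hall2}, finitely generated metabelian
groups satisfy the maximum condition for normal subgroups and are residually
finite. Thus every metabelian variety is generated by its finite members.
Being finitely based (Cohen \cite{cohen}), it has a decidable equational
theory. For arbitrary groups of derived length $3$ nothing of this kind
survives: Kharlampovich \cite{khar} found a finitely presented one with
unsolvable word problem.

Relatively free groups have many endomorphisms, and one may expect them to
behave better. Finite basis theorems were proved for centre-by-metabelian
varieties by McKay \cite{mckay}, for varieties with derived subgroups of
class $2$ by Bryant and Newman \cite{bn}, and for all nilpotent-by-abelian
varieties by Krasil'nikov \cite{kras}; see the surveys \cite{gk,dre}.
On the other hand, Kleiman \cite{kl1,kl2} constructed a finitely based
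soluble variety, of derived length at most $7$, whose non-cyclic free groups
have unsolvable word problem; cf.\ \cite{kl3,ks}. Such a variety cannot be
generated by finite groups.

This leaves the question at which derived length the change occurs. To our
knowledge, the first case not covered by Hall, derived length $3$, has
remained open. We settle it, and with it the general question.

\begin{thm}\label{three}
Let $F$ be a free group of finite rank.
\begin{itemize}
\item[(i)] The fully invariant subgroups of $F$ which contain $F'''$ satisfy
the ascending chain condition.
\item[(ii)] For each such subgroup $V$, the group $F/V$ is residually finite.
\end{itemize}
\end{thm}

\begin{cor}\label{dec}
Every variety of groups of derived length at most $3$ is generated by its
finite members, and its free groups of finite rank have solvable word
problem. There is an algorithm to decide, given words $v_1,\ldots,v_m,w$,
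whether the identities $v_i=1$ imply $w=1$ in groups of derived length at
most $3$.
\end{cor}

\begin{thm}\label{four}
There is a finitely based variety of groups of derived length at most $4$
whose free group of rank $2$ has unsolvable word problem and is not
residually finite. There is also an infinite set of identities in two
variables, none of which follows from the others in groups of derived length
at most $4$.
\end{thm}

So the least derived length of a finitely based variety with undecidable
equational theory is $4$, and so is that of a variety not generated by its
finite members. The main result is Thm.~\ref{three}. Soluble counterexamples
as such are due to Kleiman; the purpose of Thm.~\ref{four} is to match the
bound. The one deep result we use is the following.

\begin{thm}\label{jr}
{\rm Jategaonkar \cite{jat}, Roseblade \cite{rose}.}
Finitely generated abelian-by-polycyclic groups are residually finite.
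\end{thm}

Concerning the proof of Thm.~\ref{three}, we use a monoid $\Theta$ of
endomorphisms of the free metabelian group $L=F/F''$ which act on $L'$ as
scalars (Section~\ref{s2}). Tensor powers of $L'$ are noetherian under
$\Theta$; such use of symmetric tensors and Hilbert's Basis Theorem is known
from the finite basis problem, cf.\ \cite[Section 4.3]{dre}. In
Section~\ref{s3}, taking differences in the manner of Fr\'echet and van der
Corput shows that $\Z L$ is noetherian under $L$ and $\Theta$. Its
subquotients, and their homology, are approximated by modules over polycyclic
groups in Section~\ref{s4}. In Section~\ref{s5}, $V\cap F''$ is described by
an ideal $J$ of $\Z L$ and a subgroup of $H_2(L,\Z L/J)$.

The models for Thm.~\ref{four} (Section~\ref{s6}) rest on a cancellation
modulo $2$ of the kind used for infinitely based varieties by Vaughan-Lee
\cite{vl}, Bryant \cite{bry}, and Kleiman, and recently by Yue \cite{yue}.
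It turns a word into the indicator function of a prescribed set. In
Section~\ref{s7} we take for this set the configurations from which a Minsky
machine does not halt.

\section{Endomorphisms of free metabelian groups}\label{s2}

\subsection{The monoid $\Theta$}
Up to the end of Section~\ref{s5}, $F$ is free on $x_1,\ldots,x_n$ and
\[ K=F/F',\qquad L=F/F'',\qquad U=F'/F'',\qquad R=\Z K. \]
Let $I$ be the augmentation ideal of $R$, let $A=R^n$, and let
$\partial:A\to I$ be the $R$-linear surjection sending the $i$-th basis vector
to $x_i-1$. By the Magnus embedding \cite{mag},
\[ L=\{(a,k)\in A\rtimes K\mid \partial a=k-1\},\qquad U=\ker\partial . \]
Thus $U$ is a noetherian $R$-module and is torsion-free as a group.
Throughout, $D$, $E$, and $W$ denote $R$-submodules of $U$; these are normal
subgroups of $L$. We write $[u]$ for $u\in U$ considered in a group ring,
and $I(W)$ for the augmentation ideal of $\Z W$.

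For $\ell=(a,k)\in L$ and $t\in A$ put
\[ \chi_\ell(t)=\partial(t)a-\partial(a)t\in U,\qquad
   \theta_t(\ell)=(a+\chi_\ell(t),k)=[\chi_\ell(t)]\,\ell . \]
The expression $\chi_\ell(t)$ is $R$-linear in $t$ and in $a$. Hence
$\theta_t$ is an endomorphism of $L$. It induces the identity on $K$ and
multiplication by $1+\partial t$ on $U$. One has $\theta_0={\rm id}$ and
\[ \theta_s\theta_t=\theta_{s\circ t}\quad\mbox{where}\quad
 s\circ t=s+(1+\partial s)t,\quad
 1+\partial(s\circ t)=(1+\partial s)(1+\partial t). \]
Let $\Theta$ denote the monoid $(A,\circ)$. The preimage in $L$ of the group
of $\Theta$-fixed points of $L/D$ is
\[ C_D=\{\ell\in L\mid \chi_\ell(A)\subseteq D\}. \]
Since $C_D\cap U=\{u\mid Iu\subseteq D\}$, the group $(C_D\cap U)/D$ is
finitely generated and central in $L/D$. In particular, $C_D/D$ is polycyclic.

\subsection{Polycyclic quotients}
Let $\mc{W}$ be the set of all $W$ such that $U/W$ is finitely generated as a
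group. It is closed under finite intersections. A statement holds for
\emph{small} $W$ if it holds for all $W\in\mc{W}$ contained in some fixed
member of $\mc{W}$.

For $W\in\mc{W}$ the group $L/W$ is polycyclic. With
$\mf{a}_W={\rm Ann}_R(U/W)$, the rings $R/\mf{a}_W$ and $R/\mf{a}_WI$ have
finitely generated additive groups. If $t\in\mf{a}_WA$ then
$\chi_\ell(t)\in W$ for all $\ell$, so that $\theta_t$ is the identity on
$L/W$.

\begin{fact}\label{small}
For each $D$ one has $\bigcap_{W\in\mc{W}}(D+W)=D$, and $C_D\cap W=D\cap W$
for small $W$.
\end{fact}
\begin{proof}
Finitely generated $R$-modules are residually finite, which gives the first
claim. By the Artin--Rees Lemma, $I^k(U/D)$ meets $(C_D\cap U)/D$ trivially
for large $k$, and $I^kU\in\mc{W}$.
\end{proof}

\subsection{Rings of symmetric tensors}
Unadorned tensor products are over $\Z$. For an ideal $\mf{a}$ of $R$ and
$e\geq0$, the additive span $S_e(\mf{a})$ of the elements $(1+r)^{\otimes e}$,
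$r\in\mf{a}$, is a subring of the domain $R^{\otimes e}=\Z[K^e]$. Put
\[ S_e=S_e(I),\qquad S_{e,W}=S_e(\mf{a}_WI)\quad(W\in\mc{W}). \]
These are spanned by the $(1+\partial t)^{\otimes e}$ with $t\in A$ and
$t\in\mf{a}_WA$, respectively.

\begin{lem}\label{sym}
If the additive group of $R/\mf{a}$ is finitely generated, then
$S_e(\mf{a})$ is a finitely generated ring and $R^{\otimes e}$ is a finitely
generated module over it.
\end{lem}
\begin{proof}
Let $e\geq1$ and let $y$ be one of the $x_i^{\pm1}$. Choose a monic integer
polynomial $f$ of positive degree with $f(y)\in\mf{a}$ and put
\[ g_j=1+fg_1\cdots g_{j-1}\qquad(1\leq j\leq e). \]
The $g_j$ are monic of positive degree, $g_j(y)\in1+\mf{a}$, and no two of
them have a common zero in any field. Let $S\subseteq S_e(\mf{a})$ be the ring
generated by the finitely many $g_j(y)^{\otimes e}$, for all $j$ and $y$.

Consider a valuation ring $\mc{O}\supseteq S$ of the field of fractions of
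$R^{\otimes e}$, and the copies $y_1,\ldots,y_e$ of $y$ in the tensor factors.
Assume that not all $y_i$ are in $\mc{O}$. At most $e-1$ of them are, and the
residue of each of these is a zero of at most one $g_j$. So there is $j$ such
that $g_j(y_i)$ is a unit of $\mc{O}$ whenever $y_i\in\mc{O}$. For the other
$i$, the element $g_j(y_i)$ has negative value. Hence
$g_j(y)^{\otimes e}=\prod_ig_j(y_i)\notin\mc{O}$, a contradiction.
It follows that $R^{\otimes e}$ is integral, whence finite, over $S$.
As $S$ is noetherian, $S_e(\mf{a})$ is finite over $S$, too.
\end{proof}

\begin{fact}\label{poly}
Let $S$ be a finitely generated commutative ring, $G$ a polycyclic group, and
$Y$ a finitely generated $S[G]$-module. Let $\mf{b}$ be an ideal of $S$.
\begin{itemize}
\item[(i)] $Y$ is noetherian and each $H_p(G,Y)$ is finitely generated over $S$.
\item[(ii)] If $Y_1\subseteq Y$ is a submodule then
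$\mf{b}^kY\cap Y_1\subseteq\mf{b}Y_1$ for large $k$.
\item[(iii)] For large $k$, the image of $H_p(G,\mf{b}^kY)$ in $H_p(G,Y)$ is
contained in $\mf{b}H_p(G,Y)$.
\item[(iv)] If $Y\neq0$ then $\mf{c}Y\neq Y$ for some ideal $\mf{c}$ of finite
index in $S$.
\end{itemize}
\end{fact}
\begin{proof}
$S[G]$ is noetherian \cite{hall1}, so $Y$ has a resolution by finitely
generated free $S[G]$-modules. These are acyclic for $G$, and (i) follows.
Apply (i) to the module $\bigoplus_k\mf{b}^kY$ over the Rees ring
$\bigoplus_k\mf{b}^k$. The graded modules $\bigoplus_k(\mf{b}^kY\cap Y_1)$ and
$\bigoplus_kH_p(G,\mf{b}^kY)$ are then finitely generated, which gives (ii)
and (iii).

In (iv) we may assume $S=\Z[s_1,\ldots,s_m]$. Via $s_i=y_i+y_i^{-1}$, the
Laurent ring $T=\Z[y_1^{\pm1},\ldots,y_m^{\pm1}]$ is a free $S$-module. Apply
Thm.~\ref{jr} to the semidirect product of $T\otimes_SY$ with $G\times\Z^m$.
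It follows that the module $T\otimes_SY$, and hence $Y$, has a non-zero finite
quotient. Let $\mf{c}$ be the annihilator of the latter.
\end{proof}

\section{Modules with operators}\label{s3}

\subsection{$\Theta$-modules}
A $\Theta$-\emph{module} is a left $\Z L$-module $X$ with an action of
$\Theta$ by additive maps, again written $\theta_t$, such that
\[ \theta_t(\ell x)=\theta_t(\ell)\,\theta_t(x). \]
Thus $\Theta$-modules are the modules over a certain ring, and $\Z L$ is one
of them. For homology of groups we refer to Brown \cite{brown}. By
functoriality, $H_q(W,X)$ is a $\Theta$-module on which $W$ acts trivially,
and $H_q(L,X)$ is one on which $L$ acts trivially. The long exact sequences
and Hochschild--Serre spectral sequences below respect these structures.

\subsection{Induced modules}\label{ind}
A \emph{coefficient module} of degree $d$ at $D$ is a finitely generated
$S_d[C_D/D]$-module $P$, with $\theta_t$ acting as
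$(1+\partial t)^{\otimes d}$. It is noetherian. Its submodules are the
subgroups invariant under $C_D$ and $\Theta$. For $p\in P$, all $(d+1)$-fold
differences of the function $t\mapsto\theta_tp$ on the additive group $A$
vanish. The \emph{induced module} is the $\Theta$-module
\[ \Ind_DP=\Z L\otimes_{\Z C_D}P,\qquad
 \theta_t(\ell\otimes p)=\theta_t(\ell)\otimes\theta_tp . \]
This is well defined as $\Theta$ fixes $C_D/D$ pointwise. The construction is
exact in $P$, and $D$ acts trivially on $\Ind_DP$.

Let $\mc{S}_D$ consist of the $\Theta$-modules having a finite filtration whose
factors are subquotients of modules $\Ind_EP$ with $E\supseteq D$. Define
$\mc{S}_D^+$ in the same way with $E\supsetneq D$, and put $\mc{S}=\mc{S}_0$.
These classes are closed under subquotients and extensions. Observe that
$\Z L=\Ind_0\Z C_0\in\mc{S}$.

Given $E\subseteq D$ and $P$ as above, $E^{\otimes q}\otimes P$ is a module
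over $R^{\otimes q}\otimes S_d$. This ring contains $S_{q+d}$ and is finite
over it by Lemma~\ref{sym}. Let $C_D$ act diagonally. Tensors of generators of
$E$ and of $P$ generate $E^{\otimes q}\otimes P$ under
$R^{\otimes q}\otimes S_d$ and $C_D$. So $E^{\otimes q}\otimes P$ is a
coefficient module of degree $q+d$ at $D$. Since $E$ is torsion-free and acts
trivially on $P$, the same holds for its quotient
\begin{equation}\label{ext}
 \textstyle\bigwedge^qE\otimes P=H_q(E,P).
\end{equation}

\begin{lem}\label{hom}
Let $P$ be a coefficient module at $D$ and $C=C_D$. For every $W$,
\[ H_q(W,\Ind_DP)\cong\Z L\otimes_{\Z[CW]}H_q(C\cap W,P), \]
and this $\Theta$-module belongs to $\mc{S}_{D+W}$.
\end{lem}
\begin{proof}
Here $CW$ acts on $H_q(C\cap W,P)$ through $CW/W\cong C/(C\cap W)$. The natural
map from right to left is an isomorphism by Mackey's formula and Shapiro's
Lemma.

The group $B=(C\cap W)/(D\cap W)$ is finitely generated abelian, and both $C$
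and $\Theta$ act trivially on it. By \eqref{ext}, the Hochschild--Serre spectral
sequence converging to $H_*(C\cap W,P)$ has the terms
$H_a(B,\bigwedge^b(D\cap W)\otimes P)$. Computed from a resolution of finite
type for $B$, each of these is a subquotient of a finite direct power of a
coefficient module. So $H_q(C\cap W,P)$ has a finite filtration whose factors
$P_i$ are coefficient modules at $D$ with trivial action of $C\cap W$. Now
$CW\subseteq C_{D+W}$, and $\Z C_{D+W}\otimes_{\Z[CW]}P_i$ is a coefficient
module at $D+W$. The claim follows by transitivity of induction.
\end{proof}

\subsection{Submodules of induced modules}
Each $y\in\Ind_DP$ is a sum $\sum_{j=1}^m\ell_j\otimes p_j$ with pairwise
distinct cosets $\ell_jC_D$; we call the $p_j$ \emph{coefficients} of $y$. For
a $\Theta$-submodule $Y$, let $P(Y)$ be the submodule of $P$ generated by the
coefficients of the elements of $Y$. Thus $Y\subseteq\Ind_DP(Y)$.

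\begin{lem}\label{content}
There are $D_1,\ldots,D_r$, all properly containing $D$, such that
\[ I(D_1)\cdots I(D_r)\,\Ind_DP(Y)\subseteq Y. \]
Here repetitions and the empty product are allowed.
\end{lem}
\begin{proof}
Since $P(Y)$ is generated by finitely many coefficients, it suffices to prove
this for the submodule $P_1$ generated by one of them, say by the coefficient
$p_1$ of $y=\sum_{j=1}^m\ell_j\otimes p_j\in Y$. Write $\chi_j=\chi_{\ell_j}$
and, for $j>1$,
\[ E_j=D+(\chi_1-\chi_j)(A). \]
As $\theta_t(\ell_j^{-1}\ell_1)=\ell_j^{-1}[\chi_1(t)-\chi_j(t)]\ell_1$ and
$\ell_j^{-1}\ell_1\notin C_D$, we have $E_j\supsetneq D$.

The commutative ring $\Z[U\times A]$ acts on the functions
$A\to(\Ind_DP)/Y$, where $U$ acts on the values and $s\in A$ by the translation
$(\tau_sf)(t)=f(t+s)$. Consider the functions
\[ f_j(t)=\theta_t(\ell_j\otimes p_j)+Y
   =[\chi_j(t)]\ell_j\otimes\theta_tp_j+Y . \]
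Their sum is $0$ since $\theta_ty\in Y$. Let $\mf{p}_j$ be the ideal generated
by the elements $\tau_s-[\chi_j(s)]$, $s\in A$. For any function $p:A\to P$,
such an element sends $[\chi_j(t)]\ell_j\otimes p(t)$ to
\[ [\chi_j(s)]\,[\chi_j(t)]\ell_j\otimes(p(t+s)-p(t)). \]
Hence $\mf{p}_j^{d+1}f_j=0$, where $d$ is the degree of $P$. So $f_1$ is
annihilated by $\mf{p}_1^{d+1}$ and by $\prod_{j>1}\mf{p}_j^{d+1}$, and therefore
by $\prod_{j>1}(\mf{p}_1+\mf{p}_j)^{2d+1}$. The ideal $\mf{p}_1+\mf{p}_j$
contains all $[\chi_1(s)]-[\chi_j(s)]$, and $D$ acts trivially. It follows that
$f_1$ is annihilated by $\mf{J}=\prod_{j>1}I(E_j)^{2d+1}$.

Finally, $\mf{J}\,\Z L=\Z L\,\mf{J}$, and the $\theta_tp_1$ span $S_dp_1$.
Thus $\mf{J}\Ind_DP_1\subseteq Y$.
\end{proof}

\begin{pro}\label{noeth}
The following hold for every $D$.
\begin{itemize}
\item[(i)] $(\Ind_DP(Y))/Y\in\mc{S}_D^+$ for each $\Theta$-submodule $Y$ of an
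induced module $\Ind_DP$.
\item[(ii)] The members of $\mc{S}_D$ are noetherian $\Theta$-modules.
\item[(iii)] If $X\in\mc{S}_D$ then $H_q(W,X)\in\mc{S}_{D+W}$ for all $q$ and $W$.
\end{itemize}
\end{pro}
\begin{proof}
By noetherian induction, assume the statements for all $E\supsetneq D$. Then
each $X\in\mc{S}_D^+$ is noetherian and has its $H_q(W,X)$ in
$\mc{S}_D^+\cap\mc{S}_{D+W}$.

Ad (i). With the $D_j$ of Lemma~\ref{content} put $X_0=\Ind_DP(Y)$ and
$X_j=I(D_j)X_{j-1}$. There are exact sequences
\[ H_1(D_j,X_0/X_{j-1})\longrightarrow X_{j-1}/X_j\longrightarrow H_0(D_j,X_0). \]
The last term is in $\mc{S}_D^+$ by Lemma~\ref{hom}. By induction on $j$, all
$X_0/X_j$ are in $\mc{S}_D^+$. Since $X_r\subseteq Y$, so is $X_0/Y$.

Ad (ii). Let $Y_1\subseteq Y_2\subseteq\ldots$ be a chain in $\Ind_DP$. As $P$
is noetherian, we may assume that all $P(Y_i)$ are equal. Then the chain lies
between $Y_1$ and $\Ind_DP(Y_1)$ and is stationary by (i).

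Ad (iii). For a submodule $Y$ of $\Ind_DP$, use Lemma~\ref{hom}, (i), and the
exact sequence
\[ H_{q+1}(W,X_0/Y)\longrightarrow H_q(W,Y)\longrightarrow H_q(W,X_0). \]
Further long exact sequences deal with quotients of two such submodules, and
then with extensions.
\end{proof}

\begin{cor}\label{principle}
Let a class of $\Theta$-modules contain all induced modules and be closed under
extensions and under kernels of epimorphisms between its members. Then it
contains $\mc{S}$.
\end{cor}
\begin{proof}
By noetherian induction, assume that it contains $\mc{S}_D^+$. Consider
$Y_1\subseteq Y_2\subseteq\Ind_DP$ and put $X_i=\Ind_DP(Y_i)$. The module
$X_2/Y_1$ has the submodule $X_1/Y_1\in\mc{S}_D^+$ with induced quotient
$X_2/X_1$. So it belongs to the class. So does $Y_2/Y_1$, being the kernel of
$X_2/Y_1\to X_2/Y_2$.
\end{proof}

\begin{cor}\label{h2}
$H_2(L,X)$ is a noetherian $\Theta$-module for each $X\in\mc{S}$.
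\end{cor}
\begin{proof}
It has a finite filtration by subquotients of the $H_p(K,H_q(U,X))$. The
operators $\theta_t$ fix the finitely generated abelian group $K$ pointwise.
Thus these are subquotients of finite direct powers of $H_q(U,X)\in\mc{S}$.
\end{proof}

\section{Approximation by polycyclic groups}\label{s4}

\subsection{Contracting systems}
A \emph{system} $Y$ consists of $\Theta$-modules $Y_W$, given for small $W$ and
with $W$ acting trivially on $Y_W$, together with compatible morphisms
$Y_{W_1}\to Y_W$ for $W_1\subseteq W$. Systems which agree for small $W$ are
identified. Subsystems and exact sequences are defined termwise.

Call $Y$ \emph{contracting} if there is $e$ such that the following hold for
small $W$.
\begin{itemize}
\item[(C1)] $Y_W$ is a finitely generated $S_{e,W}[L/W]$-module in such a way
that $\theta_t$ acts as $(1+\partial t)^{\otimes e}$ for all $t\in\mf{a}_WA$.
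\item[(C2)] For each ideal $\mf{b}$ of finite index in $S_{e,W}$ there is
$W_1\subseteq W$ in $\mc{W}$ such that the image of $Y_{W_1}$ is contained in
$\mf{b}Y_W$.
\end{itemize}
The action of $S_{e,W}$ is determined by that of $\Theta$, so it is inherited by
subquotients. Also, powers of $\mf{b}$ are again of finite index. Let $\mc{N}$
be the class of systems having a finite filtration with contracting factors.

\begin{lem}\label{null}
\begin{itemize}
\item[(i)] $\mc{N}$ is closed under subquotients and extensions.
\item[(ii)] If $Y\in\mc{N}$ then the system of the $H_p(L/W,Y_W)$ is in $\mc{N}$.
\item[(iii)] Let $Y\in\mc{N}$ and let $\varphi_W:Y_W\to Q$ be compatible
morphisms to a fixed $\Theta$-module. Then $\bigcap_W\varphi_W(Y_W)=0$.
\end{itemize}
\end{lem}
\begin{proof}
Quotients of contracting systems are contracting, and so are subsystems by
Fact~\ref{poly}(i),(ii). This gives (i).

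In (ii) we may assume that $Y$ is contracting, by the long exact sequence. For
$t\in\mf{a}_WA$ the operator $\theta_t$ is the identity on $L/W$, so it acts on
$H_p(L/W,Y_W)$ through the coefficients. Thus (C1) follows from
Fact~\ref{poly}(i). If $Y_{W_1}$ maps into $\mf{b}^kY_W$, then the transition
map in homology factors through $H_p(L/W,\mf{b}^kY_W)$. Thus (C2) follows from
Fact~\ref{poly}(iii).

Ad (iii). Assume that the intersection contains $z\neq0$. Replace $Q$ by the
submodule generated by $z$, and $Y$ by the preimage of this. Then pass to a
simple quotient of $Q$. Now $Q$ is simple and all $\varphi_W$ are onto. In a
filtration of $Y$ with contracting factors, take the first term which is mapped
onto $Q$ for all small $W$. The preceding term is mapped to $0$ for small $W$.
Hence we may assume that $Y$ is contracting. Fix $W$. By Fact~\ref{poly}(iv)
there is $\mf{b}$ of finite index in $S_{e,W}$ with $\mf{b}Q\neq Q$. By (C2),
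some $\varphi_{W_1}$ has its image in $\mf{b}Q$, a contradiction.
\end{proof}

\subsection{Homology of small subgroups}

\begin{pro}\label{approx}
The following hold for each $X\in\mc{S}$.
\begin{itemize}
\item[(a)] For $q\geq1$, the system of the $H_q(W,X)$ belongs to $\mc{N}$.
\item[(b)] $\bigcap_{W\in\mc{W}}I(W)X=0$.
\end{itemize}
\end{pro}
\begin{proof}
We verify the hypotheses of Cor.~\ref{principle} for the class of modules
satisfying both (a) and (b).

Let $X=\Ind_DP$, with $P$ of degree $d$, and $C=C_D$. By Fact~\ref{small},
Lemma~\ref{hom}, and \eqref{ext}, for small $W$ and all $q\geq0$ one has
\begin{equation}\label{basic}
 \textstyle H_q(W,X)=\Z L\otimes_{\Z[CW]}\bigl(\bigwedge^q(D\cap W)\otimes P\bigr).
\end{equation}
Finitely many distinct cosets of $C$ remain distinct modulo
$CW\subseteq C_{D+W}$ for small $W$, since $\bigcap_W(D+W)=D$. So the case
$q=0$ of \eqref{basic} gives (b).

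Now let $q\geq1$ and $e=q+d$. For $t\in\mf{a}_WA$, the operator $\theta_t$ acts
in \eqref{basic} only on the second factor, as $(1+\partial t)^{\otimes e}$.
That factor is a coefficient module, and $S_e$ is finite over $S_{e,W}$. This
gives (C1).

Let $\mf{b}$ be of finite index in $S_{e,W}$. The ring
$T=R^{\otimes q}\otimes S_d$ is finite over $S_{e,W}$, so $T/\mf{b}T$ is finite.
Hence there is an ideal $\mf{c}$ of finite index in $R$ whose copy in the first
tensor factor lies in $\mf{b}T$. By the Artin--Rees Lemma, for large $k$ the
member $W_1=W\cap\mf{c}^kU$ of $\mc{W}$ satisfies
$D\cap W_1\subseteq\mf{c}(D\cap W)$. So $(D\cap W_1)^{\otimes q}\otimes P$ is
mapped into $\mf{b}\bigl((D\cap W)^{\otimes q}\otimes P\bigr)$. This gives (C2).

Next consider an exact sequence $0\to X_1\to X_2\to X_3\to0$. If $X_2$ and $X_3$
satisfy (a) and (b), then $X_1$ satisfies (b), obviously, and (a) by the long
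exact sequence. If $X_1$ and $X_3$ satisfy (a) and (b), then $X_2$ satisfies
(a) for the same reason. Let $z\in\bigcap_WI(W)X_2$; then $z\in X_1$ by (b) for
$X_3$. Fix $W_0\in\mc{W}$. For all $W\subseteq W_0$ in $\mc{W}$, the class of
$z$ in $H_0(W_0,X_1)$ is in the image of
\[ H_1(W,X_3)\longrightarrow H_0(W,X_1)\longrightarrow H_0(W_0,X_1). \]
By Lemma~\ref{null}(iii) this class is $0$. Thus $z\in I(W_0)X_1$ for every
$W_0$, and $z=0$.
\end{proof}

Write $X_W=X/I(W)X$.

\begin{cor}\label{kernel}
For $X\in\mc{S}$, the kernels $Y_W$ of the natural maps
$H_2(L,X)\to H_2(L/W,X_W)$ form a system in $\mc{N}$.
\end{cor}
\begin{proof}
These are edge maps of the spectral sequences
$H_p(L/W,H_q(W,X))\Rightarrow H_{p+q}(L,X)$, which are natural in $W$. So the
system $Y$ has a filtration with two factors, subquotients of the systems
$H_0(L/W,H_2(W,X))$ and $H_1(L/W,H_1(W,X))$. Apply Prop.~\ref{approx}(a) and
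Lemma~\ref{null}.
\end{proof}

\section{Derived length three}\label{s5}

\subsection{The relation module}
Put $\Lambda=\Z L$ and consider $N=F''/F'''$ as a right $\Lambda$-module under
conjugation. For $w\in F$, let $\delta_iw\in\Lambda$ be the image of the right
Fox derivative; these derivatives are defined in $\Z F$ by
$w-1=\sum_i(x_i-1)\,\delta_iw$. The map $(\delta_1,\ldots,\delta_n)$ gives the
standard exact sequence
\[ 0\to N\to\Lambda^n\to\Lambda\to\Z\to0 \]
of right modules. Hence, for each left module $X$, there is an exact sequence
\begin{equation}\label{rel}
 0\to H_2(L,X)\to N\otimes_\Lambda X\to X^n .
\end{equation}
It is natural with respect to morphisms of presentations and of coefficients.

Let $V\supseteq F'''$ be fully invariant in $F$, and put $M=(V\cap F'')/F'''$.
Let $J=J(V)$ be the two-sided ideal of $\Lambda$ generated by all
$\theta_t(\delta_im)$ with $t\in A$, $m\in V\cap F''$, and $1\leq i\leq n$. It
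is invariant under $\Theta$, so $\Lambda/J\in\mc{S}$. By \eqref{rel},
$H_2(L,\Lambda/J)$ is a subgroup of $N\otimes_\Lambda\Lambda/J=N/NJ$.

\begin{lem}\label{sandwich}
$NJ\subseteq M$, and $M/NJ$ is a $\Theta$-submodule of $H_2(L,\Lambda/J)$.
\end{lem}
\begin{proof}
Lift $\theta_t$ to an endomorphism $\alpha$ of $F$. Given $i$ and $z\in F''$,
define the endomorphism $\beta$ by $\beta(x_i)=\alpha(x_i)z$ and
$\beta(x_j)=\alpha(x_j)$ for $j\neq i$. The map
$w\mapsto\alpha(w)^{-1}\beta(w)F'''$ is a derivation from $F$ to $N$, where $F$
acts through $\alpha$. So its value at $w$ is $z\cdot\theta_t(\delta_iw)$. For
$w\in V$ this value lies in $M$. As $M$ is a submodule of $N$, we obtain
$NJ\subseteq M$.

The derivatives of the elements of $M$ lie in $J$, so $M/NJ$ is contained in
$H_2(L,\Lambda/J)$. By naturality of \eqref{rel}, the action of $\theta_t$ on
this group is induced by $\alpha$, and $M$ is invariant under $\alpha$.
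\end{proof}

\subsection{The chain condition}
\begin{proof}[Proof of Thm.~\ref{three}(i)]
Consider a chain $V_1\subseteq V_2\subseteq\ldots$. The chain of the $V_jF''$ is
stationary since $L$ satisfies the maximum condition for normal subgroups
\cite{hall1}. The chain of the $J(V_j)$ is stationary by Prop.~\ref{noeth}(ii),
say with final value $J$. By Lemma~\ref{sandwich}, from some point on the groups
$V_j\cap F''$ correspond to a chain of $\Theta$-submodules of
$H_2(L,\Lambda/J)$. This is stationary by Cor.~\ref{h2}. Hence so is the chain
of the $V_j$.
\end{proof}

\subsection{Residual finiteness}
\begin{proof}[Proof of Thm.~\ref{three}(ii)]
For $W\in\mc{W}$ let $F_W$ be its preimage in $F$, so that
$F'''\subseteq F_W'\subseteq F''$. The group $F/VF_W'$ is finitely generated and
abelian-by-polycyclic. By Thm.~\ref{jr} it suffices to show that
\[ \bigcap_{W\in\mc{W}}VF_W'=V. \]
Let $w$ belong to the intersection. Multiplying by an element of $V$, we may
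assume $w\in F''$. Then $w\in(V\cap F'')F_W'$ for all $W$.

Put $X=\Lambda/J$. Comparing \eqref{rel} with the same sequence for the
presentation $L/W=F/F_W$, we get a commutative diagram with exact rows
\[ \begin{array}{ccccccc}
0&\to&H_2(L,X)&\to&N/NJ&\to&X^n\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H_2(L/W,X_W)&\to&(F_W/F_W')\otimes_{\Z[L/W]}X_W&\to&(X_W)^n .
\end{array} \]
The image $z$ of $w$ in $N/NJ$ has the form $z=m_W+z_W$, where $m_W\in M/NJ$ and
$z_W$ is represented by an element of $F_W'$. So $z_W$ is in the kernel of the
middle vertical map.

Since $m_W$ maps to $0$ in $X^n$, the image of $z$ in $X^n$ lies in $(I(W)X)^n$
for every $W$. It is $0$ by Prop.~\ref{approx}(b). Thus $z$ and all $z_W$ belong
to $H_2(L,X)$, and $z_W\in Y_W$ in the notation of Cor.~\ref{kernel}. Therefore
the class of $z$ is in the image of each of the maps
\[ Y_W\longrightarrow H_2(L,X)/(M/NJ). \]
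By Cor.~\ref{kernel} and Lemma~\ref{null}(iii), this class is $0$. That is,
$w\in V$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{dec}]
A variety is generated by its free groups of finite rank, so the first claim
follows from Thm.~\ref{three}(ii). For the algorithm, use McKinsey's argument
\cite{mck}. Enumerate the consequences of the $v_i=1$ and the identity defining
derived length at most $3$. In parallel, search for a finite group which
satisfies these identities and violates $w=1$. One of the two searches
succeeds. Finally, by Thm.~\ref{three}(i), each $V$ is the verbal subgroup of
$F$ defined by $F'''$ and finitely many words. So the algorithm solves the word
problem of $F/V$.
\end{proof}

\section{Models of derived length four}\label{s6}

The notation from here on is independent of the preceding sections. We write
$g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$.

\subsection{The group associated with a set of polynomials}\label{group}
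Let $M=\mathbb{F}_2[\xi,\xi^{-1}]$ and $B=M\rtimes\langle\xi\rangle$, where
conjugation by $\xi$ is multiplication by $\xi$. Then $B'=(1+\xi)M$, and $B$
acts on the set $M$ by affine maps.

Consider $\Omega\subseteq M\setminus\{0\}$ with $\xi\Omega=\Omega$, and let
$\psi:M\to\{0,1\}$ be its indicator function. Let $E$ be the group generated by
elements $e_r$ ($r\in M$) and a central element $c$, subject to
\[ e_r^2=c^2=1,\qquad [e_r,e_s]=c^{\psi(r+s)} . \]
One has $c\neq1$. Indeed, order $M$ linearly and take the $\mathbb{F}_2$-vector
space with basis $M$. The bilinear form with value $\psi(r+s)$ at $(r,s)$ for
$r>s$, and $0$ otherwise, defines a central extension in which the relations
hold. The group $B$ acts on $E$ by permuting the $e_r$. It preserves the
homomorphism $\varepsilon:E\to\mathbb{F}_2$ with $\varepsilon(e_r)=1$ and
$\varepsilon(c)=0$.

\begin{lem}\label{parity}
$[v,v^m]=c^{\varepsilon(v)\psi(m)}$ for all $v\in E$ and $m\in M$.
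\end{lem}
\begin{proof}
Modulo $c$ one has $v=\prod_{r\in\Sigma}e_r$ with a finite set $\Sigma$. The
exponent of $c$ in the commutator is $\sum_{r,s\in\Sigma}\psi(r+s+m)$. Modulo
$2$, the terms $(r,s)$ and $(s,r)$ with $r\neq s$ cancel, leaving
$|\Sigma|\,\psi(m)$.
\end{proof}

Define
\[ G=(E\times E\times E)\rtimes(B\times{\rm Sym}(3)), \]
where $B$ acts diagonally and ${\rm Sym}(3)$ permutes the factors. Then
$G''\subseteq E^3$, so $G$ has derived length at most $4$. Applying
$\varepsilon$ in each factor gives an epimorphism
\begin{equation}\label{epi}
 G\longrightarrow B\times(\mathbb{F}_2^3\rtimes{\rm Sym}(3)).
\end{equation}

Fix a word $u(a,b)$ in the second derived subgroup of the free group on $a,b$
which is not an identity of ${\rm Sym}(4)$. It exists as ${\rm Sym}(4)$ is
$2$-generated and not metabelian. For $a,b\in G$ write
$u=u(a,b)=(u_1,u_2,u_3)\in E^3$ and
\[ \kappa=(c^{\varepsilon(u_1)},c^{\varepsilon(u_2)},c^{\varepsilon(u_3)}). \]
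Say that $g\in G$ \emph{lies over} $m\in M$ if its image in
$B\times{\rm Sym}(3)$ is $(m,1)$. In this case $u^g$ and $u^m$ agree modulo the
centre of $E^3$, so Lemma~\ref{parity} gives
\begin{equation}\label{select}
 [u,u^g]=\kappa^{\psi(m)} .
\end{equation}
The element $[a,b]^3$ lies over $(1+\xi)\mu$ for some $\mu\in M$. Since
${\rm Sym}(4)$ embeds into $\mathbb{F}_2^3\rtimes{\rm Sym}(3)$, by \eqref{epi}
there are $a,b\in G$ with $\kappa\neq1$ whose images in $B$ are the generator
$\xi$ and $1\in M$. For these, $\mu=1$. We call them a \emph{special pair}.

\subsection{Coding configurations}
Fix a deterministic machine with two counters, a finite set of states, and a
halting state $h$. A \emph{configuration} is a triple $\gamma=(q,i,j)$ of a
state and two natural numbers. By Minsky \cite{min}, the machine can be chosen
such that the set of configurations from which it reaches $h$ is not recursive.

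Assign pairwise distinct primes $p_\sigma>3$ to the states and to two further
symbols $\alpha,\beta$. With the cyclotomic polynomials $\Phi_k$ taken modulo
$2$, put
\[ f_\sigma(\xi)=(1+\xi)\,\Phi_{3p_\sigma}(\xi),\qquad
 \langle q,i,j\rangle=f_q(\xi)\,f_\alpha(\xi^{3^i})\,f_\beta(\xi^{3^j}). \]
Two elements of $M$ are \emph{associates} if they differ by a unit, that is, by
a power of $\xi$.

\begin{lem}\label{code}
For $\mu\in M$ and $k,l,r\in\Z$, the element
$\mu f_q(\xi^k)f_\alpha(\xi^l)f_\beta(\xi^r)$ is an associate of
$\langle q',i,j\rangle$ if and only if $\mu$ is a unit, $q=q'$, $|k|=1$,
$|l|=3^i$, and $|r|=3^j$.
\end{lem}
\begin{proof}
The $f_\sigma$ are self-reciprocal, so the conditions are sufficient. One has
$\Phi_{3p}(\xi^{3^i})=\Phi_{3^{i+1}p}(\xi)$. So the zeros of
$\langle q',i,j\rangle$ in an algebraic closure of $\mathbb{F}_2$ are roots of
unity of $3$-power order, together with simple zeros of the orders
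\[ 3p_{q'},\qquad 3^{i+1}p_\alpha,\qquad 3^{j+1}p_\beta . \]
Assume that $f_\sigma(\xi^m)$ divides $\langle q',i,j\rangle$. Then $m\neq0$
since $f_\sigma(1)=0$. Write $|m|=2^sm'$ with $m'$ odd. A root of unity of order
$3p_\sigma m'$ is a zero of $f_\sigma(\xi^m)$ of multiplicity at least $2^s$.
Hence $s=0$ and $(\sigma,m')$ is one of $(q',1)$, $(\alpha,3^i)$,
$(\beta,3^j)$. This gives the conditions on $q,k,l,r$, and then $\mu$ is a unit.
\end{proof}

\section{Unsolvability}\label{s7}

For $f=\sum_{i\in\Sigma}\xi^i$ and words $g,x$, let $g^{f(x)}$ denote the word
$\prod_{i\in\Sigma}g^{x^i}$, taken in increasing order of $i$. For each state
$q$ define a word in $z,x,y$ and in the suppressed variables $a,b$ by
\[ w_q(z,x,y)=[u,u^g]\quad\mbox{where}\quad
 g=\Bigl(\bigl(([a,b]^3)^{f_q(z)}\bigr)^{f_\alpha(x)}\Bigr)^{f_\beta(y)} . \]
With a configuration $\gamma=(q,i,j)$ associate the word
$w_\gamma=w_q(a,a^{3^i},a^{3^j})$ in the two variables $a,b$.

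Given a set $\Gamma$ of configurations, let $G(\Gamma)$ be the group of
Subsection~\ref{group}, with $\Omega$ consisting of the associates of the
$(1+\xi)\langle\gamma\rangle$, $\gamma\in\Gamma$. Substitute elements of
$G(\Gamma)$, and let $\xi^k,\xi^l,\xi^r$ be the images of $z,x,y$ in $B/M$.
Then $g$ lies over $(1+\xi)\mu f_q(\xi^k)f_\alpha(\xi^l)f_\beta(\xi^r)$. Here
$\mu$ and $\kappa$ depend on $a,b$, only. By \eqref{select} and
Lemma~\ref{code} we have the following.

\begin{fact}\label{value}
In $G(\Gamma)$ one has $w_q(z,x,y)=\kappa$ if $\mu$ is a unit, $|k|=1$, and
$(|l|,|r|)=(3^i,3^j)$ with $(q,i,j)\in\Gamma$. Otherwise $w_q(z,x,y)=1$. In
particular, considering a special pair, $w_\gamma=1$ is an identity of
$G(\Gamma)$ if and only if $\gamma\notin\Gamma$.
\end{fact}

\begin{proof}[Proof of Thm.~\ref{four}]
The group $G(\{\gamma\})$ violates $w_\gamma=1$ and satisfies $w_{\gamma'}=1$
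for all $\gamma'\neq\gamma$. This proves the second claim.

Let $\mf{V}$ be the variety of groups of derived length at most $4$ which
satisfy $w_h(z,x,y)=1$ and the following identities, for all instructions of
the machine.
\begin{itemize}
\item If in state $q$ the machine increases the first counter and passes to $q'$:
\[ w_q(z,x,y)=w_{q'}(z,x^3,y). \]
\item If in state $q$ it decreases the first counter and passes to $q'$ when
this counter is positive, and passes to $q''$ otherwise:
\[ w_q(z,x^3,y)=w_{q'}(z,x,y),\qquad w_q(z,z,y)=w_{q''}(z,z,y). \]
\item The same with $y$ in the role of $x$, for the second counter.
\end{itemize}
If $\gamma'$ is the successor of $\gamma$, then $w_\gamma=w_{\gamma'}$ is a
substitution instance of one of these. So $w_\gamma=1$ holds in $\mf{V}$ if the
machine halts from $\gamma$.

Conversely, let $\Gamma$ be the set of configurations from which it does not
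halt. No member of $\Gamma$ has state $h$, and a configuration with a successor
belongs to $\Gamma$ if and only if the successor does. Also, $|3l|$ is a power
of $3$ if and only if $|l|$ is. By Fact~\ref{value}, $G(\Gamma)$ satisfies all
defining identities of $\mf{V}$ and violates $w_\gamma=1$ for each
$\gamma\in\Gamma$.

Thus $w_\gamma=1$ in the free group of rank $2$ of $\mf{V}$ if and only if the
machine halts from $\gamma$, and the word problem of this group is unsolvable.
Since $\mf{V}$ is finitely based, McKinsey's argument shows that the group is
not residually finite.
\end{proof}

\section{Remarks}

The endomorphisms used in Lemma~\ref{sandwich} induce the identity on $F/F'$, as
do inner automorphisms, and no others were needed. So Thm.~\ref{three} holds for
all subgroups $V\supseteq F'''$ invariant under the endomorphisms with this
property. Normality alone does not suffice, in view of \cite{khar}.

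By Thm.~\ref{three}(i), any set of identities in a bounded number of variables
is equivalent, in groups of derived length at most $3$, to a finite subset.
Nothing is claimed about the finite basis problem with an unbounded number of
variables. In contrast, by Fact~\ref{value} the free soluble group of rank $2$
and derived length $4$ has continuum many fully invariant subgroups.

The groups of Section~\ref{s6} are nilpotent-by-metabelian, with class $2$. So
Thm.~\ref{three} does not extend from abelian-by-metabelian groups to these.
In the other direction one may ask the following.

\begin{prob}
Does Thm.~\ref{three} extend to varieties of metabelian-by-nilpotent groups?
\end{prob}

The algorithm of Cor.~\ref{dec} comes without any bound on its running time.

\begin{prob}
Is implication between identities in groups of derived length at most $3$
primitive recursive?
\end{prob}

\end{document}
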